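\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\HS}{HS}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\drift}{drift}
\DeclareMathOperator{\var}{var}
\let\Re\undefined\DeclareMathOperator{\Re}{Re}
\let\Im\undefined\DeclareMathOperator{\Im}{Im}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\bP}{\mathbf P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
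\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dx}{\partial_x}
\newcommand{\dt}{\partial_t}
\newcommand{\s}{\sigma}
\newcommand{\eps}{\varepsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\cj}{\overline}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent$\bullet$ {\bf #1}}

\begin{document}

\title[Sharp ill-posedness of SKdV on $\T$]
{Sharp ill-posedness of the stochastic Korteweg-de Vries equation on the circle}
\author{Claude}
\date{Autonomous unpublished manuscript}

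\subjclass[2020]{35Q53, 35R60, 60H15}
\keywords{stochastic Korteweg-de Vries equation; ill-posedness; pathwise uniqueness; uniqueness in law; shear-induced chaos}

\begin{abstract}
The Korteweg-de Vries equation on the circle is globally well-posed in $H^s$ for all $s\ge-1$. We show that this does not survive the addition of an $H^s$-valued noise: the stochastic equation is locally well-posed in $H^s$ if and only if $s\ge-\frac12$. We exhibit a translation-invariant additive noise, with the same Sobolev regularity as space-time white noise, for which the following holds for all smooth initial data. The solutions with regularized noise converge in law, globally in time, to a solution which is unique in law. However, no subsequence converges in probability on any time interval, pathwise uniqueness fails, and there is no probabilistically strong solution. The mechanism is a cascade of errors from infinite frequency through a chain of Fourier modes, each of which is made chaotic by the noise.
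\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We study the Cauchy problem for the stochastic Korteweg-de Vries equation (SKdV) on the circle $\T=\R/2\pi\Z$:
\begin{equation}\label{KDV}
\begin{cases}
\dt u+\dx^3u-3\dx(u^2)=\phi\xi\\
u|_{t=0}=u_0.
\end{cases}
\end{equation}
Here $u$ is real-valued and $\xi$ is a space-time white noise on $\R_+\times\T$. The natural hypothesis for a theory in $H^s(\T)$ is
\begin{equation}\label{HS}
u_0\in H^s(\T)\qquad\text{and}\qquad\phi\in\HS(L^2(\T);H^s(\T)),
\end{equation}
since this is exactly what places the solution of the linear equation in $H^s(\T)$.

We begin with the deterministic case $\phi=0$. Bourgain \cite{BO93} proved global well-posedness in $L^2(\T)$, and the works \cite{KPV,CKSTT} reached $s\ge-\frac12$. Below this index the solution map is not uniformly continuous on bounded sets of mean-zero data \cite{CCT}. Nevertheless, Kappeler and Topalov \cite{KT} used complete integrability to show that it extends continuously to $H^s(\T)$, globally in time, for every $s\ge-1$. Killip and Vi\c{s}an \cite{KV} found another proof which also covers the real line. The index $-1$ is optimal \cite{Moli}.

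For SKdV on the real line, the low regularity theory starts with de Bouard, Debussche, and Tsutsumi \cite{DDT1}. Recently, Greco, Oh, and Tsugawa \cite{GOT} proved global well-posedness for $s\ge0$ under the analogue of \eqref{HS} alone, as well as pathwise unconditional uniqueness in $L^2(\R)$, and they raised the problem of negative $s$. See also \cite{CG}. On the circle, pathwise unconditional well-posedness in $L^2(\T)$ is due to Greco, Oh, Sosoe, and Wang \cite{GOSW}. De Bouard, Debussche, and Tsutsumi \cite{DDT2} constructed local solutions when $\phi\in\HS(L^2;H^s)$ with $s>-\frac12$. Oh \cite{Oh} treated $\phi=\Id$, which is Hilbert-Schmidt into $H^s$ only for $s<-\frac12$. Oh, Quastel, and Sosoe \cite{OQS} made these solutions global for white noise initial data, and asked whether methods based on integrability can be carried over to SKdV.

It is thus natural to ask whether SKdV is well-posed under \eqref{HS} in the whole range $s\ge-1$ of the deterministic theory. We show that it is not. To make the negative statement as strong as possible, we use a weak notion of well-posedness, modeled on that of \cite{KT,KV}. We say that \eqref{KDV} is \emph{locally well-posed in $H^s(\T)$} if, for each $(u_0,\phi)$ as in \eqref{HS}, there are a stopping time $\tau>0$ and a process $u$ with the following property. Whenever $u_0^{(m)}\in C^\infty$ and $\phi^{(m)}\in\bigcap_k\HS(L^2;H^k)$ converge to $u_0$ and $\phi$ in the norms of \eqref{HS}, the corresponding smooth solutions satisfy
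\[
\sup_{t\le\tau}\|u^{(m)}(t)-u(t)\|_{H^s}\to0\quad\text{in probability}.
\]

Our counterexample is explicit. Let
\[
n_j=2^{j!}\qquad\text{and}\qquad n_j'=n_j+n_{j-1}.
\]
Define a Fourier multiplier by $\phi(1)=0$ and, for $k\neq0$,
\begin{equation}\label{noise}
\phi(e^{ikx})=ika_ke^{ikx},\qquad
a_k=\begin{cases}
n_{j-1}^3\,n_j^{-\frac12},&|k|=n_j,\ j\ge3,\\
n_j^{-\frac35},&|k|=n_j',\ j\ge3,\\
|k|^{-3},&\text{otherwise}.
\end{cases}
\end{equation}
Since $n_j=n_{j-1}^{\,j}$, we have $\phi\in\HS(L^2;H^s)$ for every $s<-\frac12$. A \emph{regularization} of $\phi$ is a sequence of multipliers obtained by replacing $a$ with real, even, rapidly decreasing sequences $b^{(m)}$ such that $|b^{(m)}_k|\le a_k$ and $b_k^{(m)}\to a_k$ for each $k$. Frequency truncations and convolutions with even mollifiers are examples.

\begin{theorem}\label{THM:1}
The stochastic KdV equation \eqref{KDV} is locally well-posed in $H^s(\T)$ if and only if $s\ge-\frac12$.

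More precisely, let $\phi$ be as in \eqref{noise} and $u_0\in C^\infty(\T)$. Let $u^{(m)}$ be the smooth solutions with initial data $u_0$ associated with any regularization of $\phi$. Then, for any $T>0$ and any event $A$ of positive probability, no subsequence of $u^{(m)}$ converges in probability on $A$, even in the sense of distributions on $(0,T)\times\T$.
\end{theorem}

In particular, the threshold of \cite{DDT2} is sharp. The substance of Theorem \ref{THM:1} is the negative statement. The positive one follows quickly from known properties of the Birkhoff coordinates; see Appendix \ref{SEC:A}.

The failure of convergence is not caused by the growth of any norm. Our second result shows that the regularized solutions have a universal limit in law, which contains more randomness than the noise. Solutions are understood in the sense of Definition \ref{DEF:sol}. They satisfy \eqref{KDV} as distributions, with the nonlinearity defined by mollification (Lemma \ref{LEM:sol}).

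\begin{theorem}\label{THM:2}
Let $\phi$ be as in \eqref{noise} and $u_0\in C^\infty(\T)$.

\smallskip\noindent
{\rm(i)} On a suitable filtered probability space, \eqref{KDV} has a global solution $u$. It belongs to $C(\R_+;H^s(\T))$ for every $s<-\frac12$, and all global solutions have the same law.

\smallskip\noindent
{\rm(ii)} For any regularization and any $s<-\frac12$, the solutions $u^{(m)}$ converge to $u$ in law in $C(\R_+;H^s(\T))$.

\smallskip\noindent
{\rm(iii)} Let $u$ be any solution, defined up to a stopping time $\tau$. Let $T>0$, and let $v$ be any $\s(\xi)$-measurable random variable with values in $C([0,T];H^{-1}(\T))$. Then
\[
\PP\big(\tau>T\text{ and }u=v\text{ on }[0,T]\big)=0.
\]
In particular, there is no probabilistically strong solution, even locally in time. Moreover, there are two global solutions with the same initial data and the same noise which almost surely differ on every interval $[0,T]$.
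\end{theorem}

Thus SKdV behaves like the equations of Tanaka and Tsirelson \cite{Tsi}, although its noise is additive and its deterministic part is globally well-posed and completely integrable. Pathwise non-uniqueness is known for finite-dimensional equations with rough coefficients; see \cite{LR}, and \cite{HR} for additive noise. Non-unique weak solutions have been constructed for dispersive equations in \cite{Christ,GMPR}, and for forced and stochastic fluid equations in \cite{ABC,HZZ}. The distinctive feature here is that non-uniqueness is produced by the standard regularizations of a fixed noise, while uniqueness in law holds. We are not aware of an earlier result of this kind for a dispersive equation.

Let us describe the mechanism. After the Miura transform and a normal form reduction, the $k$th Fourier coefficient of $u$ is replaced by a variable $w_k\approx u_k/(ik)$ which satisfies
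\begin{equation}\label{model}
dw_k=i\big(k^3-6k|w_k|^2\big)w_k\,dt+a_k\,d\beta_k+\text{smoother terms},
\end{equation}
where the $\beta_k$ are complex Brownian motions. Without noise, the cubic term only rotates the phase. With noise, it causes \emph{shear-induced chaos} \cite{LY,CE,Bax}: when $ka_k^2\gg1$, nearby solutions separate at the exponential rate $(ka_k^2)^{2/3}$. For $k=n_j$, this rate is $n_{j-1}^4$. On the other hand, since $n_{j+1}'-n_{j+1}=n_j$, the smoother terms for $k=n_j$ contain the martingale
\[
\frac{2i}{n_j}\,a_{n_{j+1}'}\cj{w_{n_{j+1}}}\,d\beta_{n_{j+1}'}.
\]
If two solutions disagree at frequency $n_{j+1}$, they therefore feel slightly different noises at frequency $n_j$. The discrepancy is a negative power of $n_{j+1}$, and it becomes macroscopic in a time of order $n_{j-1}^{-4}\log n_{j+1}$. These times are summable, so uncertainty descends from infinite frequency in arbitrarily short time. This is the scenario proposed by Lorenz \cite{Lor} for turbulent flows.

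In Section \ref{SEC:NF}, we derive \eqref{model}. We prove parts (i) and (ii) of Theorem \ref{THM:2} in Section \ref{SEC:law}. Section \ref{SEC:ill} contains the cascade argument, which gives part (iii) and the negative statement of Theorem \ref{THM:1}.

\begin{remark}
(i) Several of our tools come from earlier work. The isolation of the resonant term in \eqref{model}, with a gain of regularity in the remainder, goes back to \cite{TT,NTT}. Normal form reductions by integration by parts were developed in \cite{BIT}, iterated infinitely often in \cite{GKO}, and combined with Ito's formula in \cite{GOSW}. Section \ref{SEC:law} follows the generalized coupling strategy of Kulik and Scheutzow \cite{KS}. In Section \ref{SEC:ill}, we use the scaling of nilpotent systems from \cite{PW,CE,Bax}, and Lyapunov functions for the two-point motion in the spirit of \cite{BS}.

\smallskip\noindent
(ii) The symbol of $\phi$ is unbounded, so there is no conflict with \cite{Oh,OQS}. Our argument uses that a wave on the circle stays under the influence of the noise. It says nothing about Hilbert-Schmidt noise on the real line.
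\end{remark}

\section{Notations, function spaces, and the Miura transform}

\subsection{Basic notations}
We give $\T$ the normalized measure and write $e_k=e^{ikx}$ and $f=\sum f_ke_k$. The mean of $f$ is $[f]$, and $\bP f=f-[f]$. Sharp frequency projections are denoted by $\bP_{\le K}$, $\bP_{>K}$, and so on. Given two objects $f$ and $\wt f$, we set $\Delta f=f-\wt f$. The frequencies $\pm n_j$ and $\pm n_j'$ are said to be of \emph{level} $j$.

We write $\xi=\dt W$ with $W=\sum\beta_ke_k$, where $\beta_{-k}=\cj{\beta_k}$ and $d\beta_k\,d\beta_l=\mathbf 1_{k+l=0}\,dt$. Consider an Ito process $dZ=f\,dt+\sum g_i\,dB_i$ in a Hilbert space, driven by independent real Brownian motions. Its \emph{size} is
\[
|dZ|=\|f\|+\Big(\sum\|g_i\|^2\Big)^{\frac12}.
\]
If $Z$ is real-valued, we put $\drift Z=f$ and $\var Z=\sum g_i^2$.

An \emph{amplitude} is a real even sequence $b=(b_k)_{k\ne0}$ with $|b_k|\le a_k$. We denote by $\phi^b$ the multiplier with symbol $ikb_k$. The Galilean transform $u(t,x)\mapsto u(t,x-6[u_0]t)-[u_0]$ replaces $\xi$ with another white noise generating the same filtration. Outside the appendix, we therefore assume $[u_0]=0$.

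For smooth data and spatially smooth noise, \eqref{KDV} has a unique solution in $C(\R_+;C^\infty(\T))$, obtained pathwise from the equation for $u-\phi W$. The same is true with an additional smooth force. We use these standard facts freely; see, for example, \cite{DDT2} and \cite[Appendix A]{GMR}.

\subsection{Function spaces}
We need a Hilbert algebra that contains the lacunary noise. Let
\[
\alpha_k=c\Big(\jb k^{-1.02}+\sum_{j\ge3}j^{-2}\mathbf 1_{\{k\text{ is of level }j\}}\Big),
\qquad
\varpi=\sum_{i\ge1}i^{-2}\alpha^{*i},
\]
where $c$ is chosen so that $\sum\alpha_k=1$, and $\alpha^{*i}$ is the $i$-fold convolution. Then $\varpi\in\ell^1$ and $\varpi\ge\alpha$. Since $\sum_{0<i'<i}(i')^{-2}(i-i')^{-2}\les i^{-2}$, we also have $\varpi*\varpi\les\varpi$. For $\nu\ge0$, set
\[
\|f\|_{X^\nu}^2=\sum_k\jb k^{2\nu}\varpi_k^{-1}|f_k|^2.
\]
By the Cauchy-Schwarz inequality, $X^\nu$ is an algebra and
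\begin{equation}\label{emb}
\sum_k\jb k^\nu|f_k|\les\|f\|_{X^\nu}\les\|f\|_{H^{\nu+0.51}}.
\end{equation}
If $l$ is of level $j$, then $\|e_l\|_{X^\nu}\les j|l|^\nu$. Throughout the paper we fix
\[
\s=0.49.
\]
By \eqref{noise},
\begin{equation}\label{suma}
\sum_la_l\|e_l\|_{X^\nu}<\infty\quad\text{for }\nu<\tfrac12,
\qquad
\sum_{|l|\ge n_j}a_l\|e_l\|_{X^\s}\les n_j^{-0.009}.
\end{equation}
We measure the distance between amplitudes by $d(b,\wt b)=\sum_l|b_l-\wt b_l|\,\|e_l\|_{X^\s}$. For a regularization, $d(a,b^{(m)})\to0$. Finally, for $R\ge3$, we define the convex set
\[
\cB_R=\big\{r\in X^\s\text{ real}:\ [r]=0,\ \|r\|_{X^\s}\le R,\ \|r\|_{L^2}\le\log R\big\}.
\]
In bounds of the form $R^C$, the exponent is an absolute constant which may change from line to line.

Differences of solutions will be measured in the weaker norms
\begin{equation}\label{mu}
\|f\|_\mu=\|\mu(k)f_k\|_{\ell^2},\qquad
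\|f\|_*=\|\jb\dx^{0.05}f\|_\mu,\qquad
\mu(k)=\Big(1+\frac{|k|}n\Big)^{-0.71},
\end{equation}
where $n\ge1$ is a parameter. Uniformly in $n$, we have $\jb k^{-1}\les\mu(k)\le1$ and
\begin{equation}\label{mu2}
\|fe_l\|_\mu\le\mu(l)^{-1}\|f\|_\mu,\qquad\|fg\|_\mu\les\|f\|_\mu\|g\|_{X^1}.
\end{equation}

\subsection{The Miura transform}
For real $r$ of mean zero, let
\[
M(r)=\dx r+\bP(r^2),\qquad\cN(r)=6\bP(r^2)\dx r.
\]
Then $DM(r)g=\dx g+2\bP(rg)$, and Miura's identity reads
\begin{equation}\label{miura}
DM(r)\big(-\dx^3r+\cN(r)\big)=-\dx^3M(r)+3\dx\big(M(r)^2\big).
\end{equation}

\begin{lemma}\label{LEM:J}
Let $r\in\cB_R$. For each $f\in L^2$ there is a unique $g=\cJ(r)f\in H^1$ of mean zero with $DM(r)g=\bP f$. We have
\[
\|\jb\dx\cJ(r)f\|\le R^C\|f\|,
\]
where the norm is that of $X^0$, that of $H^s$ with $-1\le s\le0$, or $\|\cdot\|_\mu$. Moreover, for $\wt r\in\cB_R$,
\begin{equation}\label{resolv}
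\cJ(r)f-\cJ(\wt r)f=-2\cJ(r)\big(\Delta r\cdot\cJ(\wt r)f\big).
\end{equation}
\end{lemma}

\begin{proof}
With $\cE=\exp(2\dx^{-1}r)$, the equation says that $\dx(\cE g)=\cE(f+c)$ for a constant $c$. Hence
\[
g=\cE^{-1}\big(\dx^{-1}(\cE(f+c))+c'\big),\qquad c=-[\cE f]/[\cE],
\]
where $c'$ is determined by $[g]=0$. Jensen's inequality gives $[\cE^{\pm1}]\ge1$. Since $\|r\|_{L^2}\le\log R$, we have $\|\cE^{\pm1}\|_{X^0}\les\|\cE^{\pm1}\|_{H^1}\le R^C$. Then $\dx\cE^{\pm1}=\pm2r\cE^{\pm1}$ yields $\|\cE^{\pm1}\|_{X^1}\le R^C$. Multiplication by an element of $X^1$ is bounded for each listed norm $\|\cdot\|$, and also for $\|\jb\dx\cdot\|$. This proves the estimate. Subtracting the two equations gives \eqref{resolv}.
\end{proof}

Note that $\cJ(r)$ annihilates constants. On functions of mean zero, we set $\Gamma(r)=\cJ(r)\dx$, so that
\begin{equation}\label{Gam}
\Gamma(r)f=f-2\cJ(r)(rf),\qquad\Gamma(r)^{-1}f=f+2\dx^{-1}\bP(rf).
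\end{equation}

The map $M$ is injective, because $\Delta r=\cJ\big(\frac{r+\wt r}2\big)(M(r)-M(\wt r))$. Every smooth $u$ of mean zero equals $M(r)$ with $r=\dx\log\psi$, where $\psi>0$ is the periodic ground state of $-\dx^2+u$; the ground state energy is $-\|r\|_{L^2}^2$. By the inverse function theorem, $M^{-1}$ is smooth from $H^k$ to $H^{k+1}$. Hence, for rapidly decreasing $b$, Ito's formula and \eqref{miura} show that a smooth $u=M(r)$ solves \eqref{KDV} with $\phi=\phi^b$ if and only if
\begin{equation}\label{mKDV}
dr=\Big(-\dx^3r+\cN(r)-\sum_lb_l^2\cJ(r)|\Gamma(r)e_l|^2\Big)dt+\sum_lb_l\Gamma(r)e_l\,d\beta_l
\end{equation}
with $r(0)=M^{-1}(u_0)$. Every term of \eqref{mKDV} makes sense for $r\in X^\s$ and any amplitude.

\begin{definition}\label{DEF:sol}
Let $W$ be a cylindrical Wiener process on a filtered probability space, and let $\tau\le\infty$ be a stopping time. A \emph{solution} with amplitude $b$ up to time $\tau$ is a process $u=M(r)$, where $r$ is real, of mean zero, adapted, continuous in $X^\s$, and satisfies \eqref{mKDV} in the sense of distributions up to time $\tau$. We also call $r$ itself a solution.
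\end{definition}

The next lemma is not used later, but it justifies the terminology. A subscript $\eps$ denotes convolution in $x$ with a standard mollifier at scale $\eps$.

\begin{lemma}\label{LEM:sol}
For any solution and $t\le\tau$, we have
\[
u(t)=u_0-\int_0^t\dx^3u\,dt'+3\lim_{\eps\to0}\int_0^t\dx(u_\eps^2)\,dt'+\phi^bW(t),
\]
where the limit is in probability and in the sense of distributions.
\end{lemma}

\begin{proof}
By \eqref{emb}, $r$ is $\s$-H\"older continuous in $x$. Thus $\dx r_\eps=O(\eps^{\s-1})$ and, as in \cite{CET}, $(r^i)_\eps-r_\eps^i=O(\eps^{2\s})$ for $i=2,3$, uniformly in $x$. It follows that
\[
\cN(r)_\eps-\cN(r_\eps)=\dx O(\eps^{2\s})+O(\eps^{3\s-1}),
\qquad
u_\eps^2-M(r_\eps)^2=O(\eps^{3\s-1}).
\]
Since $3\s>1$, the image of the first difference under $DM(r_\eps)$ tends to zero as a distribution. Now apply Ito's formula to $M(r_\eps)$ and use \eqref{miura}. As $\eps\to0$, the terms containing $b_l^2$ cancel and the stochastic integral tends to $\phi^bW(t)$.
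\end{proof}

Let $r^{[j]}$ be the smooth solution with the amplitude $a^{[j]}_k=a_k\mathbf 1_{|k|<n_{j+1}}$. We need only a crude a priori bound on it.

\begin{lemma}\label{LEM:apriori}
Given $T>0$, the probability that $r^{[j]}$ stays in the interior of $\cB_{n_j}$ on $[0,T]$ tends to $1$ as $j\to\infty$.
\end{lemma}

\begin{proof}
Write $r=r^{[j]}$ and $u=M(r)$. Since $\dx r$ is orthogonal to $\bP(r^2)$, \eqref{emb} gives $\|r\|_{X^\s}\les\|u\|_{L^2}$. By Ito's formula, for any stopping time $\tau\le T$,
\[
\E\|u(\tau)\|_{L^2}^2\le\|u_0\|_{L^2}^2+T\sum_{|k|<n_{j+1}}k^2a_k^2\le n_j^{1+o(1)}.
\]
Hence $\|r\|_{X^\s}<n_j$ on $[0,T]$ with probability $1-o(1)$.

Next, let $\kappa=\log n_j$ and $A(f)=(\kappa^2-\dx^2)^{-\frac12}f(\kappa^2-\dx^2)^{-\frac12}$. A direct computation gives $\|A(f)\|_{\HS}^2\les\kappa^{-1}\|f\|_{H^{-1}}^2$. Killip, Vi\c{s}an, and Zhang \cite{KVZ} proved that
\[
I(u)=\sum_{i\ge2}\frac{(-1)^i}i\tr A(u)^i
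\]
is conserved by smooth solutions of the deterministic equation while $\|A(u)\|_{\HS}\le\frac14$. On this set, $I(u)\sim\|A(u)\|_{\HS}^2$ and $|D^2I(u)(f,g)|\les\|A(f)\|_{\HS}\|A(g)\|_{\HS}$. If $\tau$ is the exit time from this set, Ito's formula gives
\[
\E\,I(u(\tau\wedge T))\les\kappa^{-1}\Big(\|u_0\|_{H^{-1}}^2+T\sum a_k^2\Big).
\]
Thus $\tau>T$ with probability $1-o(1)$. In that case $-\dx^2+u+\kappa^2>0$ on $[0,T]$, which means that $\|r\|_{L^2}<\kappa$.
\end{proof}

\section{Normal form reduction}\label{SEC:NF}

In this section, all frequencies are non-zero. We have
\[
\cN(r)_k=2ik\sum_{k_1+k_2+k_3=k}\vartheta(k_1,k_2,k_3)\,r_{k_1}r_{k_2}r_{k_3}.
\]
Here $\vartheta=1$ if $(k_1+k_2)(k_2+k_3)(k_3+k_1)\ne0$, $\vartheta=-1$ on the permutations of $(k,k,-k)$, and $\vartheta=0$ otherwise. The terms with $\vartheta=-1$ form the resonant part
\[
\cR(r)_k=-6ik|r_k|^2r_k.
\]
We remove the other terms up to a remainder which gains regularity. It is essential that the gain also holds in the norm $\|\cdot\|_\mu$, which is weaker than $H^{-\s}$ at high frequencies.

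\subsection{Multilinear estimates}
Given a symbol $m(k_1,\dots,k_p)$, let
\[
\cT_m(f^1,\dots,f^p)_k=\sum_{k_1+\dots+k_p=k}m(k_1,\dots,k_p)\prod_{i=1}^pf^i_{k_i},
\qquad\cT_m(r)=\cT_m(r,\dots,r).
\]
Put $k_0=-k$ and $\Theta=k^3-k_1^3-\dots-k_p^3$. Let $K=K_1\ge K_2\ge\cdots$ be the decreasing rearrangement of $|k_0|,\dots,|k_p|$; note that $K_2\ge K/p$. Define
\[
\|m\|_\cG=\sup\,|m|\,K^{1.2}\prod_{i=0}^p|k_i|^{-\s}.
\]
In what follows, $\|\cdot\|_\cY$ stands for $\|\cdot\|_\mu$ or for any $X^\nu$-norm with $0\le\nu\le\s$. For $v(k)=\mu(k)$ or $v(k)=\jb k^\nu$, we have
\[
|k|^{0.22+\s}|k_1|^\s v(k)\les K^{1.2}v(k_1),
\]
as one checks separately for $|k|\ge|k_1|$ and $|k|<|k_1|$. Hence Young's inequality, or the algebra property of $X^0$, gives
\begin{equation}\label{multi}
\|\jb\dx^{0.22}\cT_m(f^1,\dots,f^p)\|_\cY\le C^p\|m\|_\cG\|f^1\|_\cY\prod_{i\ge2}\|f^i\|_{X^\s}.
\end{equation}

Let $L$ be a large parameter. For odd $p$, define sets of frequencies by
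\[
\cA_3=\{\Theta\ne0,\ K\ge L\},\qquad
\cA_p=\{|\Theta|\ge K^2/16,\ K\ge Lp^4\}\quad(p\ge5).
\]
Starting from $m_3=2ik\mathbf 1_{\Theta\ne0}$, we define symbols recursively. We put
\[
q_p=\mathbf 1_{\cA_p}\frac{m_p}{i\Theta},
\]
and let $m_{p+2}$ be the symmetrization in $k_1,\dots,k_{p+2}$ of
\begin{equation}\label{term}
2ipl\,\vartheta(k_1,k_2,k_3)\,q_p(l,k_4,\dots,k_{p+2}),\qquad l=k_1+k_2+k_3.
\end{equation}
Thus $\cT_{m_{p+2}}(r)=D\cT_{q_p}(r)\cN(r)$.

\begin{lemma}\label{LEM:symb}
Let $A_p=L^{-\max(p-7,0)/2}$. For $p\ge5$, we have $|m_p|\les A_pK_4$, even before symmetrization. For all $p\ge3$,
\[
\|q_p\|_\cG\les pA_pL^{-0.76},\qquad\|\mathbf 1_{\cA_p^c}m_p\|_\cG\les(pL)^CA_{p-2}.
\]
\end{lemma}

\begin{proof}
We first claim that, for $p=3$ and $\Theta\ne0$,
\begin{equation}\label{triple}
|\Theta|\ge2K,\qquad\text{and}\qquad|\Theta|\le K^2/2\ \Longrightarrow\ K_4\ge K/2.
\end{equation}
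Indeed, let $x,y,z$ be the three sums $k_i+k_{i'}$, $1\le i<i'\le3$, ordered so that $|x|\ge|y|\ge|z|\ge1$. Then $\Theta=3xyz$, and each of $k_0,\dots,k_3$ has the form $\frac12(\pm x\pm y\pm z)$. Hence $|\Theta|\ge2K|y|$ and $K_4\ge K-2|y|$, which gives \eqref{triple}. So either $|q_3|\le4/K$, or $|q_3|\le1$ and $K_4\ge K/2$. The bound on $\|q_3\|_\cG$ follows.

In a term of the form \eqref{term}, let $K'$, $K_4'$, and $\Theta'$ refer to the \emph{outer} frequencies $(k_0,l,k_4,\dots)$. We call $k_1,k_2,k_3$ the \emph{inner} frequencies. For a term of $m_5$, there are two possibilities.
\begin{itemize}
\item[(a)] $|\Theta'|>(K')^2/16$. Then the term is $O(|kl|/(K')^2)=O(1)$.
\item[(b)] $|\Theta'|\le(K')^2/16$. Then the term is $O(K')$. By \eqref{triple}, all outer frequencies are comparable to $K'$, so one inner frequency is $\ges K'$ and $K'\les K_4$.
\end{itemize}
Thus $|m_5|\les K_4$. For $p\ge5$, the term \eqref{term} is at most
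\begin{equation}\label{rec}
32p\,|m_p(l,k_4,\dots,k_{p+2})|/K',
\end{equation}
and it vanishes unless $K'\ge Lp^4$. Hence $|m_7|\les1$ and, by induction, $|m_p|\les A_p$ for $p\ge7$, with a constant independent of $p$. In particular $|q_p|\les A_p/K$ for $p\ge5$, which gives the bound on $\|q_p\|_\cG$.

It remains to estimate $m_p$ outside $\cA_p$. The case $p=3$ and the region $K<Lp^4$ are trivial. So assume that $p\ge5$, $K\ge Lp^4$, and $|\Theta|<K^2/16$.

Consider first a term of $m_5$ of type (b). Let $K''=\max(|l|,|k_1|,|k_2|,|k_3|)$, so that $K,K'\le2K''$. The inner phase $l^3-k_1^3-k_2^3-k_3^3=\Theta-\Theta'$ is at most $(K'')^2/2$ in modulus. By \eqref{triple}, or by the definition of $\vartheta$ if this phase vanishes, $|l|,|k_1|,|k_2|,|k_3|\ge K''/2$. Thus all six frequencies are comparable to $K$, and the bound $O(K)$ suffices since $1+1.2<6\s$. All other terms are $O(A_p)$.

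\step{Case 1:} $K_3>K^{\frac12}$.
Here $\prod_i|k_i|^\s\ge p^{-1}K^{1.225}$, so the bound $O(A_p)$ suffices.

\step{Case 2:} $K_3\le K^{\frac12}$.
Terms of type (b) do not occur. It suffices to prove that
\begin{equation}\label{half}
|m_p|\les pA_{p-2}K^{-\frac12}.
\end{equation}
Exactly two of $k_0,\dots,k_p$ exceed $K^{\frac12}$ in modulus, and they have opposite signs. Their sum vanishes, since otherwise $|\Theta|\ge K^2-pK^{\frac32}\ge K^2/2$. If both are inner, then $\vartheta=0$. In every other term $K'\ge K$ and $K_4'\le K^{\frac12}$, since at most three outer frequencies are large. For $p\ge7$, \eqref{half} now follows from \eqref{rec} and $|m_{p-2}|\les A_{p-2}K_4'$.

Let $p=5$. By (a), a term is $O(K^{-\frac12})$ unless $k$ is large and equals an inner frequency, say $k_1$. Then $k_2+k_3=-(k_4+k_5)$. If this number is zero, the term vanishes. Otherwise, the term equals
\[
\frac{4ikl}{(k_4+k_5)(l+k_4)(l+k_5)}=\frac{4i}{k_4+k_5}+O(K^{-\frac12}).
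\]
The leading part changes sign when $(k_2,k_3)$ and $(k_4,k_5)$ are exchanged, so it disappears under symmetrization. This proves \eqref{half}.
\end{proof}

Given $R\ge3$, take $L=C'R^{10}$ with a large absolute constant $C'$, and set
\[
B(r)=\sum_p\cT_{q_p}(r),\qquad\cQ(r)=\sum_p\cT_{\mathbf 1_{\cA_p^c}m_p}(r),\qquad w=r+B(r).
\]
These maps preserve real functions of mean zero and vanish at $r=0$. By \eqref{multi} and Lemma \ref{LEM:symb}, for $r\in\cB_R$ and $1\le i\le3$,
\begin{equation}\label{Bbd}
\begin{aligned}
\|\jb\dx^{0.22}D^iB(r)(f^1,\dots,f^i)\|_\cY&\le\tfrac12\|f^1\|_\cY\prod_{2\le i'\le i}\|f^{i'}\|_{X^\s},\\
\|\jb\dx^{0.22}D\cQ(r)f\|_\cY&\le R^C\|f\|_\cY.
\end{aligned}
\end{equation}
In particular, on $\cB_R$ we have
\begin{equation}\label{equiv}
\|B(r)\|_{X^{0.71}}\le R,\qquad\tfrac12\|\Delta r\|_\cY\le\|\Delta w\|_\cY\le2\|\Delta r\|_\cY.
\end{equation}

\subsection{The normal form equation}
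Define
\begin{align*}
G(r)&=(\Id+DB(r))\Gamma(r),\\
F_0(r)&=\cQ(r)+\cR(r)-\cR(w),\\
F_l(r)&=\tfrac12D^2B(r)\big(\Gamma(r)e_l,\Gamma(r)e_{-l}\big)-(\Id+DB(r))\cJ(r)|\Gamma(r)e_l|^2\quad(l\ne0),
\end{align*}
and $F^b=F_0+\sum_lb_l^2F_l$.

\begin{proposition}\label{PROP:NF}
While a solution $r$ with amplitude $b$ stays in $\cB_R$, we have
\begin{equation}\label{NF}
dw=\big(-\dx^3w+\cR(w)+F^b(r)\big)dt+\sum_lb_lG(r)e_l\,d\beta_l.
\end{equation}
Moreover, for $r,\wt r\in\cB_R$, amplitudes $b,\wt b$, and $f$ of mean zero,
\begin{gather}
\|\jb\dx^{0.2}(F_0(r)-F_0(\wt r))\|_\cY\le R^C\|\Delta r\|_\cY,\label{NF0}\\
\|F^b(r)\|_{X^{0.69}}\le R^C,\qquad\|G(r)^{\pm1}f-f\|_{X^{0.69}}\le R^C\|f\|_{X^\s},\label{NF1}\\
\|F^b(r)-F^{\wt b}(\wt r)\|_{X^\s}+\sum_l\|b_lG(r)e_l-\wt b_lG(\wt r)e_l\|_{X^\s}
\le R^C\big(\|\Delta r\|_{X^{\s-0.2}}+d(b,\wt b)\big).\label{NF2}
\end{gather}
\end{proposition}

\begin{proof}
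Fix $k$, and apply Ito's product rule and \eqref{mKDV} to each monomial in $B(r)_k$. In $d\cT_{q_p}(r)_k$, the terms $-\dx^3r+\cN(r)$ produce
\[
ik^3\cT_{q_p}(r)_k-\cT_{\mathbf 1_{\cA_p}m_p}(r)_k+\cT_{m_{p+2}}(r)_k.
\]
Summing over $p$ and adding $ik^3r_k+\cN(r)_k$, we obtain $ik^3w_k+\cR(r)_k+\cQ(r)_k$. The other terms of \eqref{mKDV} and the Ito corrections give the terms with $F_l$ and $G$. Since $K_4\le\prod_i|k_i|^\s$, all sums converge absolutely and are bounded on $\cB_R$, by Lemma \ref{LEM:symb}, \eqref{emb}, and \eqref{suma}. Dominated convergence therefore justifies summation under the Lebesgue and Ito integrals. This proves \eqref{NF}.

By \eqref{equiv}, $|r_k|\les R|k|^{-\s}$ and $|B(r)_k|\les R|k|^{-0.71}$. Hence $\cR(r)_k-\cR(w)_k$, as a function of $r_k$ and $B(r)_k$, has partial derivatives $O(R^2|k|^{-0.2})$ and $O(R^2|k|^{0.02})$, respectively. Together with \eqref{Bbd}, this gives \eqref{NF0}. By Lemma \ref{LEM:J} and \eqref{Gam}, the operators $\cJ(r)$ and $\Gamma(r)^{\pm1}-\Id$ map $X^0$ to $X^1$ with norm at most $R^C$. Their differences at $r$ and $\wt r$ have norm at most $R^C\|\Delta r\|_{X^0}$. Combining these facts with \eqref{Bbd}, \eqref{NF0}, and \eqref{suma} yields \eqref{NF1} and \eqref{NF2}.
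\end{proof}

\begin{lemma}\label{LEM:mode}
Let $r$ be a solution with amplitude $b$ which stays in $\cB_R$ up to a stopping time $\tau\le T$. Then, on $[0,\tau]$,
\[
|w_k|=|b_k\widehat\beta_k+y_k|,
\]
where each $\widehat\beta_k$ is a standard complex Brownian motion and
\[
\E\sum_k\jb k^{1.38}\varpi_k^{-1}\sup_{t\le\tau}|y_k(t)|^2\le C_TR^C.
\]
\end{lemma}

\begin{proof}
Let $\omega_k(t)=\int_0^{t\wedge\tau}(k^3-6k|w_k|^2)dt'$. By L\'evy's theorem, $\widehat\beta_k=\int e^{-i\omega_k}d\beta_k$ is a Brownian motion. By \eqref{NF}, the process $y_k=e^{-i\omega_k}w_k-b_k\widehat\beta_k$ satisfies
\[
dy_k=e^{-i\omega_k}\Big(F^b(r)\,dt+\sum_lb_l(G(r)e_l-e_l)\,d\beta_l\Big)_k,\qquad y_k(0)=w_k(0).
\]
Apply Doob's inequality for each $k$ and sum, using \eqref{NF1}, \eqref{suma}, \eqref{equiv}, and the smoothness of $r(0)$.
\end{proof}

\section{Global well-posedness in law}\label{SEC:law}

The key step is the following comparison with the truncated dynamics.

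\begin{proposition}\label{PROP:law}
Given $T>0$, there is a sequence $\eps_j\to0$ with the following property. If $r$ is a global solution with an amplitude $b$ such that $d(a,b)\le n_{j+1}^{-0.009}$, then the laws of $r$ and $r^{[j]}$ on $C([0,T];X^\s)$ are within Prokhorov distance $\eps_j$.
\end{proposition}

We first deduce the positive part of Theorem \ref{THM:2}.

\begin{proof}[Proof of Theorem \ref{THM:2}\,{\rm(i)} and {\rm(ii)}]
Let $r^{(m)}=M^{-1}(u^{(m)})$. By Proposition \ref{PROP:law}, the laws of $r^{(m)}$ form a Cauchy sequence for each $T$. Hence they converge on $C(\R_+;X^\s)$. By the same proposition, every global solution with amplitude $a$ has the limiting law.

The pairs $(r^{(m)},W)$ are tight in $C(\R_+;X^\s\times H^{-1})$. Let $(r,W)$ be a subsequential limit in law. Independence of the future increments of $W$ from the past of the pair is preserved in the limit, so $W$ is a Wiener process for the filtration generated by $(r,W)$. Each Fourier mode of each coefficient in \eqref{mKDV} is a Lipschitz function of $(r,b)$ on $\cB_R$. By the convergence theorem for stochastic integrals \cite{KP}, $r$ is a solution with amplitude $a$.

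Finally, Lemma \ref{LEM:mode}, \eqref{suma}, and \eqref{equiv} show that $r^{(m)}$ is bounded in probability in $C([0,T];X^\nu)$ for every $\nu<\frac12$. By interpolation, it converges in law in each of these spaces. Since $M:X^\nu\to H^{\nu-1}$ is continuous, the proof is complete.
\end{proof}

\begin{proof}[Proof of Proposition \ref{PROP:law}]
Let $n=n_j$ and $N=n_{j+1}$. We use the normal form with $R=2n$. All constants from Section \ref{SEC:NF} are then at most $n^C$, and $n^CN^{-c}\to0$ for fixed $C,c>0$. We will choose, in this order, parameters
\[
\Lambda\ll K\ll\kappa\ll K',
\]
each a fixed power of $n$. In particular, $K'<N$ for large $j$.

\step{Step 1: a controlled solution.}
Let $\wt r$ be the smooth solution with amplitude $a^{[j]}$, driven by
\[
\wt\beta_l=\beta_l+a_l^{-1}\int_0^th_l\,dt',
\qquad
h=\mathbf 1_{t\le\tau}\,\kappa\,\bP_{\le K'}G(\wt r)^{-1}\bP_{\le K}\Delta w.
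\]
Here $\tau$ is the minimum of $T$ and the first time at which one of the following occurs:
\begin{equation}\label{stop}
\wt r\in\partial\cB_n,\qquad\max(\Psi(w),\Psi(\wt w))=\Lambda,\qquad\|\Delta r\|_{X^\s}=n^{-1},
\end{equation}
where
\[
\Psi(w)=\|w\|_{X^{0.499}}^2+\sum_{k\notin\{\pm n_i\}}|k|^{1.1}|w_k|^2.
\]
Up to time $\tau$, both $r$ and $\wt r$ lie in $\cB_R$.

In terms of $\wt u=M(\wt r)$, the control is the smooth force $\dx h$. It has finite rank and depends in a locally Lipschitz way on $\wt u\in L^2$. The $L^2$ energy estimate for differences of smooth solutions and a pathwise contraction argument for $h$ show that $\wt r$ is well defined and adapted. Since $h$ is bounded, Girsanov's theorem gives a probability measure $\QQ\sim\PP$ under which $\wt W=\sum\wt\beta_le_l$ is a Wiener process. Under $\QQ$, the process $\wt r$ has the law of $r^{[j]}$.

Apply Lemma \ref{LEM:mode} to $r$ under $\PP$ and to $\wt r$ under $\QQ$. If $\Lambda$ is a sufficiently large power of $n$, then
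\begin{equation}\label{PQ}
\PP\big(\Psi(w(\tau))=\Lambda\big)+\QQ\big(\Psi(\wt w(\tau))=\Lambda\big)+\QQ\big(\wt r(\tau)\in\partial\cB_n\big)\to0,
\end{equation}
where we used Lemma \ref{LEM:apriori} for the last term.

\step{Step 2: an energy estimate.}
In this step, $\|\cdot\|$ is the $X^\s$-norm and $t\le\tau$. Let $Y$ be $\Delta w$ with the modes $\pm n_i$, $i>j$, removed. By the bound on $\Psi$ and \eqref{suma},
\[
\|\Delta w-Y\|+d(b,a^{[j]})\le n^CN^{-0.009}.
\]
By \eqref{equiv}, the right-hand side of \eqref{NF2} is therefore at most
\[
n^C\big(\|\bP_{\le K}Y\|+K^{-0.2}\|Y\|+N^{-0.009}\big).
\]
Choose $K>n$ so that $n^CK^{-0.2}\le1$ and $\Lambda K^{-0.1}\le1$. The second condition gives $|k|(|w_k|^2+|\wt w_k|^2)\le2$ for the retained modes with $|k|>K$. On these modes, $\cR$ has Lipschitz constant $O(1)$. On the modes $|k|\le K$, its Lipschitz constant is at most $n^CK$.

The control adds to the equation for $\wt w$ the drift
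\[
G(\wt r)h=\kappa\bP_{\le K}Y-\kappa G(\wt r)\bP_{>K'}\big(G(\wt r)^{-1}-\Id\big)\bP_{\le K}Y.
\]
By \eqref{NF1}, the last term has norm at most $\kappa n^C(K')^{-0.2}\|Y\|$. Given $\kappa$, we choose $K'$ so that this is at most $\|Y\|$. Ito's formula, applied mode by mode, now gives
\[
\drift\|Y\|^2\le(n^CK-2\kappa)\|\bP_{\le K}Y\|^2+C\|Y\|^2+n^CN^{-0.018}.
\]
Take $\kappa=n^CK$. By Gronwall's inequality,
\begin{equation}\label{gron}
\sup_{t\le T}\E\|Y(t\wedge\tau)\|^2\le C_Tn^CN^{-0.018}.
\end{equation}

\step{Step 3: conclusion.}
Since $a_l\ge|l|^{-3}$, the relative entropy of $\PP$ with respect to $\QQ$ is bounded by
\[
C\,\E\int_0^\tau\sum_l|h_l/a_l|^2dt\le C_Tn^CN^{-0.018}\to0.
\]
By Pinsker's inequality, $\|\PP-\QQ\|_{\rm TV}\to0$. Together with \eqref{PQ} and \eqref{gron}, this shows that each alternative in \eqref{stop} has $\PP$-probability $o(1)$. Hence $\sup_{t\le T}\|\Delta r\|_{X^\s}\le n^{-1}$ with probability $1-o(1)$, while the law of $\wt r$ is within $o(1)$ of that of $r^{[j]}$ in total variation. All bounds are uniform in $r$ and $b$.
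\end{proof}

\section{Pathwise ill-posedness}\label{SEC:ill}

From now on, all solutions have amplitude $a$. Fix $R\ge3$ and $t_0>0$; constants may depend on both. Let $\beta'$ be a complex Brownian motion independent of $W$. Given $J\ge3$, let $W^J$ be obtained from $W$ by replacing the increments of the single mode $\beta_{n_{J+1}'}$ after time $t_0$ with those of $\beta'$, and likewise for the conjugate mode. The next proposition says that this change has an effect which does not diminish as $J\to\infty$.

\begin{proposition}\label{PROP:casc}
There are $C$ and $j_0$ with the following property. Let $(W,\beta')$ be a Wiener process for some filtration. Let $r$ and $\wt r$ be adapted solutions, driven by $W$ and $W^J$ respectively, which stay in $\cB_R$ up to a stopping time $\tau\le2t_0$ and agree up to time $\tau\wedge t_0$. Then, for $j_0\le j\le J$,
\[
\PP\Big(\tau=2t_0,\ \sup_{t\le2t_0}\|r-\wt r\|_{X^\s}\le n_j^{-1}\Big)\le C2^{-j}.
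\]
\end{proposition}

\subsection{Proofs of the main theorems}
We first complete the proofs of the theorems, assuming Proposition \ref{PROP:casc}.

\begin{proof}[Proof of Theorem \ref{THM:2}\,{\rm(iii)}]
Suppose that the probability in question is positive, and put $t_0=T/2$. A continuous injection between Polish spaces has a Borel inverse on its range. Applying this to $M$, we find a Borel map $f$ with values in $C([0,T];X^\s)$ such that, with positive probability, $\tau>T$ and $r=f(W)$ on $[0,T]$. Take $R$ large, and replace $\tau$ with the minimum of $\tau$, $T$, and the exit time from $\cB_R$. Then the event
\[
A=\{\tau=T,\ r=f(W)\text{ on }[0,T]\}
\]
has positive probability.

Let $U(t)=(r(t\wedge\tau),t\wedge\tau)$, and let $U^0$ be the restriction of $U$ to $[0,t_0]$. Let $\Pi(W,U^0;\cdot)$ be the conditional law of $U$ given $(W,U^0)$. The pairs $(W,U^0)$ and $(W^J,U^0)$ have the same law. Following Yamada and Watanabe \cite{YW}, we sample $\wt U$ from $\Pi(W^J,U^0;\cdot)$, conditionally independently of $U$ given $(W,\beta',U^0)$. Then $(\wt U,W^J)$ has the law of $(U,W)$, and $\wt U=U$ on $[0,t_0]$. For $t\ge t_0$, the conditional law of $(U,\wt U)|_{[0,t]}$ depends only on $U^0$ and on the noises up to time $t$. Hence $(W,\beta')$ is a Wiener process for the joint filtration, and Proposition \ref{PROP:casc} applies with the stopping time $\tau\wedge\wt\tau$.

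Any measurable function $g$ of $(W,U^0)$, with values in a separable Banach space, is a limit in probability of functions of $U^0$ and finitely many $\beta_k$. Therefore $g(W^J,U^0)\to g(W,U^0)$ in probability as $J\to\infty$. We apply this to $f$ and to $\pi(W,U^0)=\PP(A\,|\,W,U^0)$. If $\wt A$ is the analogue of $A$ for $(\wt U,W^J)$, then
\[
\PP(A\cap\wt A)=\E\big[\pi(W,U^0)\pi(W^J,U^0)\big]\to\E[\pi^2]>0.
\]
On $A\cap\wt A$ we have $r-\wt r=f(W)-f(W^J)$, which tends to zero in probability. Thus Proposition \ref{PROP:casc} gives $\E[\pi^2]\le C2^{-j}$ for every $j\ge j_0$. This is a contradiction.

It follows that, for a global solution, the conditional law of $u|_{[0,T]}$ given $W$ almost surely has no atoms, since an atom could be selected measurably. Two conditionally independent copies of $u$ given $W$ are solutions for their joint filtration, and they almost surely differ on every interval $[0,T]$.
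\end{proof}

\begin{proof}[Proof of Theorem \ref{THM:1}]
The positive statement is Proposition \ref{PROP:A}. For the negative one, suppose that along a subsequence $\jb{u^{(m)},\psi}$ converges in probability on $A$ for each $\psi\in C_c^\infty((0,T)\times\T)$. These random variables are functions of $W$. Hence they also converge in probability on $A'=\{\PP(A\,|\,W)>0\}$, to limits $v_\psi(W)$.

By Section \ref{SEC:law}, a further subsequence of $(u^{(m)},W)$ converges in law to $(u,W)$, where $u$ is a global solution. Since the law of $W$ is fixed, $(u^{(m)},g(W))\to(u,g(W))$ in law for every measurable $g$ with values in $\R^2$. Thus $\jb{u,\psi}=v_\psi(W)$ almost surely on $A'$. Countably many test functions determine $u|_{[0,T]}$. So on $A'$ it coincides with a measurable function of $W$, contradicting Theorem \ref{THM:2}\,(iii).
\end{proof}

\subsection{The equation for the difference}
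We turn to Proposition \ref{PROP:casc}. Set
\[
T_j=n_{j-1}^{-1},\qquad\zeta_j=w_{n_j}/a_{n_j},\qquad\wt\zeta_j=\wt w_{n_j}/a_{n_j}.
\]
Let $z_j=|\Delta\zeta_j|$ for $j\le J$, and $z_{J+1}=|\zeta_{J+1}|$. Separation at level $j$ is expressed by the event
\[
\Omega_j=\Big\{\tau=2t_0,\ \int_{t_0}^{t_0+T_{j-1}}z_j^2\,dt\ge T_{j-1}^3\Big\}.
\]
Our goal is to show that
\begin{equation}\label{goal}
\PP(\Omega_{j+1}\setminus\Omega_j)\les2^{-j},\qquad j_0\le j\le J.
\end{equation}

Fix a large $j$, and write
\[
n=n_j,\qquad N=n_{j+1},\qquad N'=N+n,\qquad\zeta=\zeta_j,\qquad\rho=|\zeta(t_0)|.
\]
We use the norms \eqref{mu} with this $n$. The symbol $o(1)$ refers to $j\to\infty$, uniformly in $J$. Note that $2^j$, $n_{j-1}$, and $\log N$ are all $n^{o(1)}$, while $n=N^{o(1)}$.

Let $\tau_j^*$ be the first time $t\ge t_0$ at which $t\ge\min(\tau,t_0+T_{j-1})$ or one of the following conditions fails:
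\begin{gather}
|w_k|+|\wt w_k|<2^j\big(a_k+|k|^{-\frac23}\big)\quad\text{for }0<|k|\le2N,\label{good1}\\
\rho>2^{-j},\qquad\big||\zeta|-\rho\big|+\big||\wt\zeta|-\rho\big|<2^{-j}\rho.\label{good2}
\end{gather}
By Lemma \ref{LEM:mode} and Chebyshev's inequality, \eqref{good1} fails before $\tau$ with probability $O(j4^{-j})$. The same lemma shows that $|\zeta|$ and $|\wt\zeta|$ are moduli of complex Brownian motions, up to errors whose suprema are $O(n^{-0.19})$ in $L^2(\PP)$. So, on $\{\tau=2t_0\}$, \eqref{good2} fails on $[t_0,t_0+T_{j-1}]$ with probability $O(4^{-j}+16^jT_{j-1})$. Hence
\begin{equation}\label{good}
\PP\big(\tau=2t_0,\ \tau_j^*<t_0+T_{j-1}\big)\les2^{-j}.
\end{equation}
This holds for all large $j$, including $j=J+1$. From now on, $j\le J$ and $t_0\le t<\tau_j^*$.

Let
\[
dS=\frac{2i}n\big(a_{N'}\cj{w_N}\,d\beta_{N'}+a_Nw_{N'}\,d\beta_{-N}\big),
\qquad\eta=2^jn^2N^{-1.1},
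\]
and define $\wt S$ in the same way from $\wt w$ and $W^J$. By \eqref{good1}, $|dS|+|d\wt S|\les\eta$. The next lemma shows that $S$ is the only significant influence of the levels above $j$.

\begin{lemma}\label{LEM:diff}
We have
\[
d\Delta w=\big(-\dx^3\Delta w+\bP_{<N/2}(\cR(w)-\cR(\wt w))\big)dt+e_n\,d\Delta S+e_{-n}\,d\cj{\Delta S}+dZ,
\]
where $dZ$ has size $\les\|\Delta w\|_\mu+\eta$ in the norm $\|\cdot\|_*$.
\end{lemma}

\begin{proof}
We subtract the two equations \eqref{NF}. The contribution of $F_0$ is controlled by \eqref{NF0} and \eqref{equiv}. Moreover,
\[
\|\bP_{\ge N/2}\cR(w)\|_*\les\sup_{|k|\ge N/2}|k|^{0.05+0.02-\s}\mu(k)\le N^{-1.13+o(1)}\le\eta,
\]
and the same holds for $\wt w$. It remains to treat the terms indexed by $l$. Let $\cH$ be the set of frequencies of level greater than $j$.

\step{Case 1:} $l\notin\cH$.
The two solutions are driven by the same $\beta_l$. Let $c_l=\mu(l)^{-1}+\|e_l\|_{X^\s}$, so that $\sum_{l\notin\cH}a_lc_l\les1$ uniformly in $j$. By Lemma \ref{LEM:J}, \eqref{Gam}, and \eqref{mu2},
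\[
\|\jb\dx(\Gamma(r)-\Gamma(\wt r))e_l\|_\mu\les c_l\|\Delta r\|_\mu,
\qquad
\|\jb\dx(\cJ(r)-\cJ(\wt r))f\|_\mu\les\|f\|_{X^0}\|\Delta r\|_\mu.
\]
The first bound controls the $L^2$-norm, so $|\Gamma(r)e_l|^2-|\Gamma(\wt r)e_l|^2$ is $O(c_l^2\|\Delta r\|_\mu)$ in $L^2$. Using \eqref{Bbd} with the difference in the first slot, we obtain
\[
\|(G(r)-G(\wt r))e_l\|_*\les c_l\|\Delta r\|_\mu,\qquad\|F_l(r)-F_l(\wt r)\|_*\les c_l^2\|\Delta r\|_\mu.
\]
Summing against $a_l$ and $a_l^2$ gives $O(\|\Delta w\|_\mu)$.

\step{Case 2:} $l\in\cH$.
Here we estimate each solution separately. Write $\Gamma(r)e_l=e_l+g_l$ with $g_l=-2\cJ(r)(re_l)$. Up to factors $|l|^{o(1)}$, we have
\begin{gather*}
a_l\les|l|^{-\frac12},\qquad\|e_l\|_\mu\les|l|^{-0.71},\qquad\|e_l\|_{X^\s}\les|l|^\s,\\
\|g_l\|_{X^1}\les1,\qquad\|g_l\|_{L^2}\les\|re_l\|_{H^{-1}}\les|l|^{-\s}.
\end{gather*}
Expand the $D^2B$ term in $F_l$, placing $e_{\pm l}$ in the first slot of \eqref{Bbd} whenever it is present. In the other term of $F_l$, use $\cJ(r)1=0$. This gives $\|F_l(r)\|_*\le|l|^{-0.22+o(1)}$, so the drift terms contribute at most $N^{-1.22+o(1)}\le\eta$.

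We turn to the noise terms. The operator $\Id+DB(r)$ is bounded for $\|\cdot\|_*$. The terms $a_le_l$ contribute at most $N^{-1.16+o(1)}$. The terms $a_lg_l$ of level at least $j+2$ contribute at most $n_{j+2}^{-0.4}$. Both bounds are less than $\eta$.

This leaves $a_lg_l$ with $l=\pm N,\pm N'$. By \eqref{good1} and \eqref{equiv}, $|r_k|\les2^jN^{-\frac23}$ when $N/4\le|k|\le2N$ and $|k|\ne N,N'$. Since $\jb k^{-0.95}\in\ell^2$, it follows that
\[
re_{N'}=r_{-N'}+\cj{w_N}e_n+f,\qquad re_{-N}=r_N+w_{N'}e_n+f',
\]
where $f$ and $f'$ are $O(2^jN^{-\frac23})$ in $H^{-0.95}$. Now $\cJ(r)$ annihilates constants, maps $H^{-0.95}$ to $H^{0.05}$, and satisfies $\cJ(r)e_n=(in)^{-1}\Gamma(r)e_n$. Therefore
\[
g_{N'}=\frac{2i}n\cj{w_N}\,\Gamma(r)e_n,\qquad g_{-N}=\frac{2i}nw_{N'}\Gamma(r)e_n,
\]
up to errors $O(2^jN^{-\frac23})$ in $\|\cdot\|_*$. After multiplication by $a_l$, these errors are at most $N^{-\frac76+o(1)}\le\eta$. The main terms add up to $G(r)e_n\,dS$, and $l=-N',N$ give its complex conjugate. Finally, $\|G(r)e_n-e_n\|_*\les1$ by Lemma \ref{LEM:J} and \eqref{Bbd}. So we may replace $G(r)e_n$ with $e_n$ at a cost $O(\eta)$.
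\end{proof}

\subsection{The two-point motion of one mode}
By \eqref{NF} and \eqref{NF1},
\begin{equation}\label{zeta}
d\zeta=i(n^3-g|\zeta|^2)\zeta\,dt+d\beta_n+dE,\qquad g=6n_{j-1}^6,\qquad|dE|\les n^{-0.19}.
\end{equation}
The same equation holds for $\wt\zeta$, with the same $\beta_n$ and an error $\wt E$. By Lemma \ref{LEM:diff}, $d\Delta E=d\Sigma+dZ_n/a_n$, where $\Sigma=\Delta S/a_n$ and
\begin{equation}\label{Zn}
|dZ_n|\les n^{-0.05}(\|\Delta w\|_\mu+\eta).
\end{equation}
The martingale $\Sigma$ is orthogonal to $\beta_{\pm n}$, and $d\Sigma\,d\Sigma=0$. Define $\iota\ge0$ by $d\Sigma\,d\cj\Sigma=\iota^2dt$. For $j<J$,
\[
\iota^2=\frac4{n^2a_n^2}\big(a_{N'}^2|\Delta w_N|^2+a_N^2|\Delta w_{N'}|^2\big).
\]
For $j=J$, the two Brownian motions at frequency $N'$ have independent increments, and $|\Delta w_N|^2$ is replaced with $|w_N|^2+|\wt w_N|^2$. In both cases,
\begin{equation}\label{iota}
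2^{-j}z_{j+1}\,\eta/a_n\le\iota\les\eta/a_n.
\end{equation}

Introduce the differences of angles and of actions,
\[
\theta=\arg(\zeta/\wt\zeta)\in\R/2\pi\Z,\qquad I=|\wt\zeta|^2-|\zeta|^2.
\]
Ito's formula gives
\begin{equation}\label{two}
\begin{aligned}
d\theta&=gI\,dt-\Im\frac{\Delta\zeta\,d\beta_n}{\zeta\wt\zeta}+\Im\frac{d\Sigma}{\wt\zeta}+\text{error},\\
dI&=-2\Re\big(\cj{\Delta\zeta}\,d\beta_n\big)-2\Re\big(\cj{\wt\zeta}\,d\Sigma\big)+\text{error}.
\end{aligned}
\end{equation}
The Ito corrections due to $\beta_n$ alone vanish for $\theta$, since $d\beta_n\,d\beta_n=0$, and they cancel for $I$. Since $\Sigma$ is orthogonal to $\beta_{\pm n}$, each error term has size at most
\[
2^{Cj}\big(|dZ_n|/a_n+n^{-0.19}(|\Delta\zeta|+\iota)\big).
\]

We now rescale. Let
\[
\lambda=(2g^2\rho^2)^{\frac13},\qquad P=gI/\lambda,\qquad X=(\theta,P),\qquad\fd=|\Delta\zeta|/\rho.
\]
In $|X|$, we take $\theta\in(-\pi,\pi]$. The number $\lambda$ is known at time $t_0$, and \eqref{good1} and \eqref{good2} give
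\begin{equation}\label{lam}
2^{-j}T_j^{-4}\le\lambda\le n^{o(1)},\qquad(\lambda\rho^2)^{-1}=o(1).
\end{equation}
Since $|\Delta\zeta|^2=2|\zeta\wt\zeta|(1-\cos\theta)+(|\zeta|-|\wt\zeta|)^2$ and $I^2/\rho^4=2P^2/(\lambda\rho^2)$, we have
\begin{equation}\label{dist}
1-\cos\theta\les\fd^2\les\min(1,|X|^2),\qquad\fd^2=2(1-\cos\theta)+o(1)|X|^2.
\end{equation}

Apart from the error terms, $X$ has drift $(\lambda P,0)$. The variance of $P$ is $\lambda(\fd^2+\iota^2|\wt\zeta|^2/\rho^2)$, and that of $\theta$ is $O((\fd^2+\iota^2)/\rho^2)$. So the covariance matrix is
\[
\lambda(\fd^2+\iota^2)\Big[\begin{pmatrix}0&0\\0&1\end{pmatrix}+o(1)\Big].
\]
Let $\fe$ be the size of the error terms in the equation for $X$. By \eqref{Zn} and \eqref{iota},
\begin{equation}\label{err1}
\fe\le n^{-0.05+o(1)}(\|\Delta w\|_\mu+\eta)/a_n.
\end{equation}
Alternatively, we may count all of $E$ and $\wt E$, including $\Sigma$, as errors. By \eqref{zeta}, the same description of $X$ then holds with
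\begin{equation}\label{err2}
\iota\text{ replaced by }0\qquad\text{and}\qquad\fe\le n^{-0.19+o(1)}.
\end{equation}
In either description, suppose that a function $f$ and a number $\ell>0$ satisfy, at the current point,
\[
\ell|\nabla f|+\ell^2|\nabla^2f|\les1,\qquad\fd+\iota\les\ell,\qquad\fe\le n^{-0.02}\ell.
\]
Then
\begin{equation}\label{ito}
\begin{aligned}
\drift f(X)&=\lambda\Big(Pf_\theta+\tfrac12(\fd^2+\iota^2)\big(f_{PP}+o(\ell^{-2})\big)\Big)+O(n^{-0.01}),\\
\var f(X)&\les\lambda(\fd^2+\iota^2)\ell^{-2}+n^{-0.01}.
\end{aligned}
\end{equation}
Near $X=0$ and for $\iota=0$, the generator is thus close to $\lambda\cL$, where
\[
\cL=P\partial_\theta+\tfrac12\theta^2\partial_P^2.
\]
The following explicit Lyapunov function expresses the instability of the origin.

\begin{lemma}\label{LEM:V}
There is a function $V$ on $\R^2$, homogeneous of degree two, which away from the origin is smooth and positive and satisfies
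\[
V_{PP}\ge1\qquad\text{and}\qquad\cL\log V\ge c>0.
\]
\end{lemma}

\begin{proof}
Let $\varkappa=4^{-\frac13}$, $V_0=(P+\varkappa\theta)^2+\varkappa^2\theta^2$, and $H=P^2(P+2\varkappa\theta)^2/V_0^2$. A direct computation, using $4\varkappa^3=1$, gives
\[
\cL\log V_0=2\varkappa H.
\]
The functions $H$ and $\cL H$ are homogeneous of degree zero. Where $H=0$, we have $\theta\ne0$, $\nabla H=0$, and $H_{PP}>0$, so $\cL H>0$. By compactness of the unit circle, $V=V_0e^{\eps H}$ has the required properties for small $\eps>0$.
\end{proof}

\begin{lemma}\label{LEM:U}
There are small constants $c_0,q>0$ with the following property. Let $\ell_0\ge0$ be a constant, and set
\[
\ell^2=\ell_0^2+V(X),\qquad U=\log\ell^2,\qquad\gamma=(V(X)+\iota^2)/\ell^2.
\]
As long as $|X|\le c_0$, $\ell>0$, $\iota\le c_0\ell_0$, and $\fe\le n^{-0.02}\ell$, we have
\begin{equation}\label{Udrift}
\drift U\ge c\lambda\gamma-Cn^{-0.01},
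\qquad
\drift e^{-qU}\le\big(-c\lambda\gamma+Cn^{-0.01}\big)e^{-qU}.
\end{equation}
\end{lemma}

\begin{proof}
The function $V$ is $C^1$ with bounded second derivatives, and the quadratic variation of $X$ does not charge $\{X=0\}$. Hence Ito's formula applies, by mollification, with $\nabla^2V(0)$ interpreted as $\nabla^2V_0$.

Since $U$ is a convex function of $\log V$ with derivative $V/\ell^2$, Lemma \ref{LEM:V} gives $\cL U\ge cV/\ell^2$. By \eqref{dist}, replacing $\theta^2$ with $\fd^2$ in $\cL U$ costs $O((c_0^2+o(1))V/\ell^2)$. Moreover,
\[
\iota^2U_{PP}=\iota^2\Big(\frac{V_{PP}}{\ell^2}-\frac{V_P^2}{\ell^4}\Big)\ge\frac{\iota^2}{\ell^2}-Cc_0^2\frac V{\ell^2}.
\]
For small $c_0$, \eqref{ito} now gives the first inequality. It also gives $\var U\les\lambda\gamma+n^{-0.01}$, and the second inequality follows for small $q$.
\end{proof}

\subsection{Proof of Proposition \ref{PROP:casc}}
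We prove \eqref{goal} in two steps. First, separation at level $j+1$ drives $X$ from the origin to a distance $c_0$ within time $T_j$. This time is too short for the lower levels to interfere. Second, $X$ stays away from the origin for long enough to produce $\Omega_j$.

\step{Step 1: escape from the origin.}
Let $\ell_0=C_0\eta/a_n$, where $C_0$ is so large that $\iota\le c_0\ell_0$; see \eqref{iota}. Let $U$ be as in Lemma \ref{LEM:U}, and let $Y$ be $\Delta w$ with the modes $\pm n$ removed. Define
\[
U^*(t)=\sup_{[t_0,t]}U,\qquad\fm(t)=\eta^2+\sup_{[t_0,t]}|\Delta w_n|^2.
\]
Let $\tau_1$ be the minimum of $\tau_j^*$ and the first time $t\geq t_0$ at which one of the following occurs:
\begin{align*}
&\text{(a)}\ \ |X|=c_0,&&\text{(b)}\ \ \|Y\|_\mu^2=n^{0.02}\fm,\\
&\text{(c)}\ \ U^*-U=0.02\log n,&&\text{(d)}\ \ t=t_0+T_j.
\end{align*}
By \eqref{dist}, $\fm/a_n^2\les4^je^{U^*}$. So before $\tau_1$, \eqref{err1} gives
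\[
\fe\le n^{-0.04+o(1)}\fm^{\frac12}/a_n\le n^{-0.03+o(1)}\ell,
\]
and Lemma \ref{LEM:U} applies. Since $X(t_0)=0$ and $\ell_0\ge N^{-1.1}$, we also have $0\le U-U(t_0)\les\log N$. We now show that (b), (c), and (d) are unlikely on $\Omega_{j+1}$.

For $|k|<N/2$ and $k\ne\pm n$, we have
\[
|k|(|w_k|^2+|\wt w_k|^2)\les n_{j-1}^{0.02}+4^j.
\]
This follows from the $X^\s$-bound when $|k|\le2n_{j-1}$, and from \eqref{good1} otherwise. Thus, for large $j$, Lemma \ref{LEM:diff} gives $\drift\|Y\|_\mu^2\le T_j^{-1}(\|Y\|_\mu^2+\fm)$. Since $\fm$ is non-decreasing, the process
\[
e^{-(t-t_0)/T_j}\big(1+\|Y\|_\mu^2/\fm\big),
\]
stopped at $\tau_1$, is a supermartingale with initial value $1$. So (b) occurs with probability $O(n^{-0.02})$.

Next, consider $e^{q(U^*-U)}$. The process $U^*$ increases only when $U^*=U$. By \eqref{Udrift} and Gronwall's inequality,
\[
\E\,e^{q(U^*-U)(\tau_1)}\les1+\E\big[U^*(\tau_1)-U(t_0)\big]\les\log N.
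\]
So (c) occurs with probability $O(n^{-0.02q}\log N)$.

Finally, $\gamma\ge\iota^2/\ell_0^2\ges4^{-j}z_{j+1}^2$ by \eqref{iota}. Hence \eqref{Udrift} and \eqref{lam} give
\[
\E\int_{t_0}^{\tau_1}z_{j+1}^2\,dt\les8^jT_j^4\log N.
\]
By Markov's inequality, $\Omega_{j+1}$ and (d) occur together with probability $O(8^jT_j\log N)$.

All three bounds are $O(2^{-j})$. In view of \eqref{good}, we conclude that
\begin{equation}\label{step1}
\PP\big(\Omega_{j+1}\setminus\{\text{(a) occurs at }\tau_1\}\big)\les2^{-j}.
\end{equation}

\step{Step 2: persistence of the separation.}
If (a) does not occur at $\tau_1$, put $\tau_2=\tau_1$. Otherwise, let $\tau_2$ be the minimum of $\tau_j^*$ and the first time $t\ge\tau_1$ at which
\[
|X|=n^{-0.1}\qquad\text{or}\qquad\int_{\tau_1}^tz_j^2\,dt'=T_{j-1}^3.
\]
On $[\tau_1,\tau_2]$ we use the description \eqref{err2}, which requires no information on the other modes. Lemma \ref{LEM:U} applies with $\ell_0=0$ and $\gamma=1$ whenever $|X|\le c_0$. Let $0\le\chi\le1$ be a smooth function which is supported in $\{|X|<c_0\}$ and equals $1$ on $\{|X|\le c_0/2\}$.

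The drift of $\chi V^{-q}$ is negative where $|X|\le c_0/2$. Elsewhere it is $O(\lambda)$, by \eqref{ito} with $\ell=1$. This function vanishes at time $\tau_1$ when (a) occurs, so
\begin{equation}\label{return}
\PP\big(\tau_2>\tau_1,\ |X(\tau_2)|=n^{-0.1}\big)\le n^{-0.2q+o(1)}.
\end{equation}

Next, let $f_1=P\sin\theta/(1+P^2)$. By \eqref{ito} and \eqref{dist},
\[
\drift f_1(X)\ge\lambda\Big(\frac{P^2}{1+P^2}-C\fd^2\Big)-Cn^{-0.01}.
\]
Where $|X|\ge c_0/2$, we have $P^2/(1+P^2)+\fd^2\ges1$, and the drift of $\chi\log V$ is $O(\lambda)$. Where $|X|\le c_0/2$, the drift of $\chi\log V$ is $\ges\lambda$. Hence, for a large constant $C_1$, the function $f=\chi\log V+C_1f_1$ satisfies
\[
\drift f(X)\ge\lambda(c-C\fd^2),\qquad|f(X)|\les\log n
\]
on $[\tau_1,\tau_2]$. Divide by $\lambda$ and take expectations. Since $\fd^2\le4^jz_j^2$, we obtain
\[
\E[\tau_2-\tau_1]\les2^jT_j^4\log n+4^jT_{j-1}^3.
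\]
As $\tau_1\le t_0+T_{j-1}/2$, Markov's inequality gives
\begin{equation}\label{long}
\PP(\tau_2=t_0+T_{j-1})\les2^{-j}.
\end{equation}
On $\Omega_{j+1}$, outside the events in \eqref{good}, \eqref{step1}, \eqref{return}, and \eqref{long}, we must have $\int_{\tau_1}^{\tau_2}z_j^2\,dt=T_{j-1}^3$. Then $\Omega_j$ occurs. This proves \eqref{goal}.

\step{Step 3: the cascade.}
If $\tau=2t_0$ and $\tau_{J+1}^*=t_0+T_J$, then \eqref{good2} gives $z_{J+1}\ge2^{-J-2}$ on $[t_0,t_0+T_J]$, and so $\Omega_{J+1}$ occurs. By \eqref{good} and \eqref{goal},
\[
\PP\big(\{\tau=2t_0\}\setminus\Omega_j\big)\les\sum_{i=j}^{J+1}2^{-i}\les2^{-j}.
\]
On $\Omega_j$, there is a time at which $|\Delta w_{n_j}|\ge a_{n_j}T_{j-1}\ge n_j^{-\frac12}$. By \eqref{emb} and \eqref{equiv}, $\|\Delta r\|_{X^\s}>n_j^{-1}$ at that time, provided that $j_0$ is large. This completes the proof of Proposition \ref{PROP:casc}.\qed

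\appendix

\section{Local well-posedness for \texorpdfstring{$s\ge-\frac12$}{s at least -1/2}}\label{SEC:A}

In this appendix, we prove the positive statement of Theorem \ref{THM:1}. We write the equation in Birkhoff coordinates, as Kuksin and Piatnitski \cite{KuP} did for smooth noise.

We use the following facts; see \cite{KMT} and \cite[Theorems 1.1 and 1.2\,(i)]{KM}. For $s\ge-1$, the Birkhoff map $\Phi$ is a real analytic diffeomorphism from the mean-zero subspace of $H^s(\T)$ onto
\[
\mathfrak h=\Big\{(z_k)_{k\ge1}:\ \sum k^{2s+1}|z_k|^2<\infty\Big\}.
\]
After a rescaling and a choice of orientation, it transforms the deterministic equation into $\dt z_k=i(k^3+\omega_k^\star(z))z_k$ with $\omega_k^\star$ real. For $s\ge-\frac12$, the map $\omega^\star:\mathfrak h\to\ell^\infty$ is real analytic.

\begin{proposition}\label{PROP:A}
For $s\ge-\frac12$, the equation \eqref{KDV} is locally well-posed in $H^s(\T)$.
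\end{proposition}

\begin{proof}
Let $c(t)=[u_0]+[\phi W(t)]$, and let $\psi(t)$ be $\bP\phi$ followed by translation by $6\int_0^tc\,dt'$. Suppose first that the data and the noise are smooth. Then
\[
v(t,x)=u\Big(t,x-6\int_0^tc\,dt'\Big)-c(t)
\]
has mean zero and solves \eqref{KDV} with $\phi$ replaced by the adapted operator $\psi(t)$. By Ito's formula, $z=\Phi(v)$ satisfies
\begin{equation}\label{birk}
dz_k=i(k^3+\omega_k^\star(z))z_k\,dt+\frac12\sum_iD^2\Phi_k(v)(\psi f_i,\psi f_i)\,dt+D\Phi_k(v)\psi\,dW,
\end{equation}
where $(f_i)$ is a real orthonormal basis of $L^2(\T)$ and $v=\Phi^{-1}(z)$.

Now let $(u_0,\phi)$ be as in \eqref{HS}. On a small ball in $\mathfrak h$ around $\Phi(\bP u_0)$, the maps $\omega^\star$, $D\Phi\circ\Phi^{-1}$, and $D^2\Phi\circ\Phi^{-1}$ are bounded and Lipschitz. Multiply them by a Lipschitz cutoff which is supported in this ball and equals $1$ on a concentric ball of radius $2\delta$. Then \eqref{birk} becomes a semilinear equation with a unitary group and globally Lipschitz coefficients. It has a unique mild solution $z$ with $z(0)=\Phi(\bP u_0)$; see \cite[Chapter 7]{DZ}.

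For smooth approximations of $(u_0,\phi)$, we have $c^{(m)}\to c$ uniformly on $[0,1]$ in probability. By strong continuity of translations and dominated convergence,
\[
\E\int_0^1\|\psi^{(m)}-\psi\|_{\HS(L^2;H^s)}^2\,dt\to0.
\]
Gronwall's inequality then shows that the solutions $z^{(m)}$ of the cut-off equations converge to $z$ in $L^2(\PP;C([0,1];\mathfrak h))$. Let $\tau$ be the minimum of $1$ and the first time at which $\|z-z(0)\|_{\mathfrak h}=\delta$. With probability tending to one, $z^{(m)}$ stays on $[0,\tau]$ in the region where the cutoff equals $1$, and then it coincides there with $\Phi(v^{(m)})$. Undoing the transformations, we conclude that $u^{(m)}$ converges in $C([0,\tau];H^s)$ in probability, to a limit which does not depend on the approximation.
\end{proof}

\end{document}
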